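# The Approximate S-Lemma and the Matrix Cube Theorem Are Optimal: Sharp Tractability Thresholds for Robust Optimization beyond Concavity

Claude

*Autonomous unpublished manuscript*

**Abstract.** Robust and distributionally robust programs have exact convex reformulations of polynomial size when their constraints are concave in the uncertain parameters. Without concavity one resorts to safe semidefinite approximations, whose conservatism is bounded by the approximate S-lemma and by the matrix cube theorem. We prove that no polynomial-time method improves on these bounds unless P = NP. For quadratic constraints whose uncertainty set is an intersection of $L$ concentric ellipsoids, the best achievable tightness factor is $(1+o(1))\sqrt{2\ln L}$. For linear matrix inequalities with interval uncertainty of rank $\mu$, it is exactly the constant $\vartheta(\mu)$ of Ben-Tal and Nemirovski. We deduce sharp thresholds for a class of two-stage problems over Wasserstein balls and for the circumradius of symmetric polytopes. We also show that the approximation threshold of Boolean quadratic programming in $d$ variables is $(1+o(1))\ln d$.

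**Keywords:** (Distributionally) Robust Optimization, Safe Approximations, Hardness of Approximation.

## 1 Introduction

A decision maker who protects a constraint against all parameter values in an uncertainty set faces infinitely many inequalities. Robust optimization is practical because these inequalities can often be replaced with a small convex system.

Zhen, Kuhn and Wiesemann (2021) give a general account of this phenomenon. Their primal-worst-equals-dual-best principle yields exact finite convex reformulations of robust constraints that are concave in the uncertain parameters. It also covers worst-case expectations of maxima of finitely many concave functions.

Many basic models violate concavity. Uncertain least squares constraints, conic quadratic constraints and linear matrix inequalities are all convex in the uncertain parameters, and their robust counterparts are typically NP-hard. The standard remedy is to lift the uncertainty so that the constraint becomes affine, and then to dualize. The result is a safe approximation: it protects against the given uncertainty set, at the price of protecting against a larger one.

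Two theorems bound the required inflation, which is called the tightness factor. The approximate S-lemma (Nemirovski, Roos and Terlaky 1999; Ben-Tal, Nemirovski and Roos 2002) treats quadratic constraints. The matrix cube theorem (Ben-Tal and Nemirovski 2002) treats linear matrix inequalities. Much of robust conic optimization rests on them (Ben-Tal, El Ghaoui and Nemirovski 2009).

This paper asks whether any tractable method can be less conservative, and it shows that none can unless P = NP. We establish the following results.

*(i)* For quadratic constraints and an intersection of $L$ concentric ellipsoids, the optimal tightness factor is $(1+o(1))\sqrt{2\ln L}$ (Section 3). The lower bound already holds for symmetric polytopes and the constraint $\|z\|_2^2\le x$. The same method determines the approximation threshold of Boolean quadratic programming, including its leading constant.

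*(ii)* For linear matrix inequalities with independent uncertain blocks of any fixed polyhedral pattern, the optimal tightness factor is an explicit Gaussian constant, and the standard approximation attains it (Section 4). In particular, the matrix cube theorem is optimal for every rank.

*(iii)* For two-stage problems with $\ell_1$-recourse over Wasserstein balls, the optimal inflation of the radius is $(1+o(1))\sqrt{2\ln L}$, where $L$ is the number of recourse variables (Section 5).

It is known that the analyses of the standard relaxations cannot be substantially improved. Nemirovski, Roos and Terlaky (1999) and Alon et al. (2006) exhibit logarithmic gaps, and Helton et al. (2019) prove that $\vartheta(\mu)$ is sharp for the matrix cube relaxation. These results concern particular semidefinite programs. The complexity of solving robust linear programs exactly is classified by Poss et al. (2026).

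The lower bounds against arbitrary algorithms that we know of are weaker than ours. For the circumradius of symmetric polytopes and the width of point sets, Brieden (2002) rules out constant factors. Varadarajan et al. (2007) rule out $(\log L)^{c}$ for some $c>0$ under quasi-polynomial reductions.

Boolean quadratic programs can be approximated within $O(\log d)$ (Nemirovski, Roos and Terlaky 1999; Megretski 2001; Charikar and Wirth 2004). Hardness was shown for $(\log d)^c$ by Arora et al. (2005), for $(\log d)^{1/6-o(1)}$ by Khot and Safra (2013), and for $(\log d)^{1-o(1)}$ by Minzer and Zheng (2024), always under quasi-polynomial reductions. Khot and O'Donnell (2009) give related results based on unique games. For the matrix cube problem, the case $\mu=2$ follows from Briët, Regev and Saket (2017), because maximizing a convex quadratic function over a cube is a matrix cube problem of rank two. We are not aware of sharp hardness results for $\mu\ge3$.

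Our proofs borrow several ideas. The first reduction splits labels among the neighbors of a vertex, as in the set cover reductions of Lund and Yannakakis (1994) and Feige (1998). Its derandomization uses a pairwise independent analogue of the Poisson functional representation of Li and El Gamal (2018). The second reduction follows the subspace method of Guruswami et al. (2016) and Briët, Regev and Saket (2017). It combines the smoothing of Khot (2002) with the tensorization of Dinur and Steurer (2014).

**Notation.** We write $[n]=\{1,\dots,n\}$, $\langle A,B\rangle=\operatorname{tr}(A^\top B)$ and $\ln^+=\max\{\ln,0\}$. The relation $\succeq$ is the semidefinite order on symmetric matrices. Inputs to algorithms are rational. Appendix A states the two hardness results that we import, Appendix B contains the proofs, and Appendix C collects three lemmas.

## 2 Safe Approximations

Consider an uncertain constraint whose uncertainty set is scaled by a level $\rho>0$. Let $\mathcal X(\rho)$ be the set of decisions that are robustly feasible at level $\rho$. This set shrinks as $\rho$ grows.

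**Definition 1 (Safe Approximation).** A family of sets $\mathcal X'(\rho)$ is a safe approximation with tightness factor $\theta$ if $\mathcal X(\theta\rho)\subseteq\mathcal X'(\rho)\subseteq\mathcal X(\rho)$ for all $\rho>0$.

Our lower bounds make no assumption on the form of the approximation.

**Definition 2 (Test).** A test with tightness factor $\theta$ is a polynomial-time algorithm that receives the problem data, a decision $x$ and a level $\rho$. It must accept if $x\in\mathcal X(\theta\rho)$ and reject if $x\notin\mathcal X(\rho)$.

Every safe approximation with a polynomial-time membership algorithm provides a test. Our upper bounds are explicit semidefinite programs of polynomial size, which we regard as tractable in the usual sense that they can be solved to a prescribed accuracy.

## 3 Robust Quadratic Optimization

Let $M(x)$, $p(x)$ and $r(x)$ be affine in $x$, with $M(x)$ symmetric.

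$$\boxed{\;z^\top M(x)z+2p(x)^\top z\le r(x)\qquad\forall z\in\rho\mathcal Z\;}\tag{RQ}$$

**Robust Quadratic Constraint**

The uncertainty set is $\mathcal Z=\{z\in\mathbb R^d\mid z^\top Q_\ell z\le1\ \ \forall\ell\in[L]\}$, and we impose the following condition.

**(C)** The matrices $Q_\ell$ are positive semidefinite, and their sum is positive definite.

This covers all symmetric polytopes with $2L$ facets. Replacing $zz^\top$ with a matrix $Z\succeq zz^\top$ makes the constraint affine in $(z,Z)$, and dualization gives the following system.

$$\boxed{\;\exists\lambda\ge0:\quad\begin{pmatrix}r(x)-\rho^2\sum_\ell\lambda_\ell&-p(x)^\top\\-p(x)&\sum_\ell\lambda_\ell Q_\ell-M(x)\end{pmatrix}\succeq0\;}\tag{RQ$'$}$$

**Safe Approximation of the Robust Quadratic Constraint**

Let $\tau_L>1$ solve $\sqrt\tau\,e^{-(\tau-1)/2}=1/(4L)$, so that $\tau_L=2\ln L+\ln\ln L+O(1)$. The next result is the approximate S-lemma. We include its known proof in order to track the leading constant.

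**Proposition 1 (Approximate S-Lemma).** *System (RQ′) is a safe approximation of (RQ) with tightness factor $\sqrt{\tau_L}$.*

Our first main result shows that this factor cannot be improved to first order.

**Theorem 2 (Optimality of the Approximate S-Lemma).** *Let $\varepsilon\in(0,1)$. Unless* P = NP, *no test for (RQ) has tightness factor $\sqrt{(2-\varepsilon)\ln L}$ for all sufficiently large $L$. This holds even if $\mathcal Z$ is a symmetric polytope and the constraint reads $\|z\|_2^2\le x$.*

The hard instances are equally conic quadratic constraints $\|z\|_2\le x$. Theorem 2 therefore applies to robust least squares and robust conic quadratic programming as well. It is a consequence of the following gap result.

**Proposition 3 (Gap Problem for Symmetric Polytopes).** *Let $\varepsilon\in(0,1)$. Consider an integer matrix $A$ with $L$ rows and full column rank. Let $\varphi$ be a positive definite diagonal quadratic form with $\varphi\le1$ on $\mathcal Y=\{y\mid\|Ay\|_\infty\le1\}$. It is NP-hard to distinguish the following cases, even if $L$ exceeds any prescribed constant.*

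*(a) There is a $y$ with $Ay\in\{-1,0,1\}^L$ and $\varphi(y)=1$.*

*(b) We have $\varphi(y)\le1/((2-\varepsilon)\ln L)$ for all $y\in\mathcal Y$.*

The constant 2 arises as follows. We design a random linear form that has modulus at most one at any vector encoding a solution of a given label cover instance. If the instance is far from satisfiable, the same form behaves at every $y$ like a sum of many independent symmetric terms with small variances. The tails of such a sum are essentially at least Gaussian. Among $L$ suitable realizations of the form, one therefore reaches about $\sqrt{2\varphi(y)\ln L}$.

We next consider box uncertainty. Here the threshold depends on whether squared terms are present.

**Theorem 4 (Box Uncertainty and Boolean Quadratic Programming).** *Let $\mathcal Z=[-1,1]^d$, $p=0$ and $\varepsilon\in(0,1)$. The following statements hold.*

*(i) For general $M$, system (RQ′) has tightness factor $(1+o(1))\sqrt{2\ln d}$. It is NP-hard to approximate $\max_{z\in\mathcal Z}z^\top Mz$ within a factor of $(2-\varepsilon)\ln d$.*

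*(ii) If $M$ has zero diagonal, then (RQ′) has tightness factor $(1+o(1))\sqrt{\ln d}$. It is NP-hard to approximate $\max_{z\in\{-1,1\}^d}z^\top Mz$ within a factor of $(1-\varepsilon)\ln d$.*

Since $p=0$, approximation ratios for the maximum are squares of tightness factors. The upper and lower bounds thus match in both cases.

## 4 Robust Semidefinite Optimization

Let $A_0(x)$ and $A_{ij}(x)$ be symmetric $n\times n$ matrices that are affine in $x$. Let $\mathcal Z$ be the product of simplices $\{z\ge0\mid\sum_{j\in[J]}z_{ij}\le1\ \ \forall i\in[I]\}$.

$$\boxed{\;A_0(x)\succeq\sum_{i\in[I]}\sum_{j\in[J]}z_{ij}A_{ij}(x)\qquad\forall z\in\rho\mathcal Z\;}\tag{RS}$$

**Robust Semidefinite Constraint**

We fix a *pattern* $\mathcal D=(\Delta_1,\dots,\Delta_J)$ of rational symmetric $\mu\times\mu$ matrices, not all negative semidefinite. We assume that every block follows this pattern.

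**(P)** For every $x$ and $i\in[I]$ there is an $R_i\in\mathbb R^{\mu\times n}$ with $A_{ij}(x)=R_i^\top\Delta_jR_i$ for all $j\in[J]$.

Define $h(w)=\max\{0,w^\top\Delta_1w,\dots,w^\top\Delta_Jw\}$. Then (RS) is equivalent to
$$w^\top A_0(x)w\ge\rho\sum_{i\in[I]}h(R_iw)\qquad\forall w\in\mathbb R^n.\tag{1}$$
The standard approximation majorizes each block separately.

$$\boxed{\;\exists Y_i\succeq0:\quad Y_i\succeq A_{ij}(x)\ \ \forall i,j,\qquad A_0(x)\succeq\rho\sum_{i\in[I]}Y_i\;}\tag{RS$'$}$$

**Safe Approximation of the Robust Semidefinite Constraint**

**Definition 3 (Gaussian Constant of a Pattern).** We set
$$\theta(\mathcal D)=\sup\ \mathbb E[h(\xi)]\,/\,\mathbb E[h(\gamma_\xi)]\ \in[1,+\infty].$$
The supremum ranges over all finitely supported random vectors $\xi$ in $\mathbb R^\mu$ that are symmetric about the origin and satisfy $\mathbb E[h(\xi)]>0$. Here $\gamma_\xi$ is the centered Gaussian vector with the covariance of $\xi$.

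The denominator is positive because $h$ is continuous and nonnegative and the support of $\gamma_\xi$ contains that of $\xi$.

**Theorem 5 (Optimal Tightness Factor of a Pattern).** *The following statements hold.*

*(i) If $\theta(\mathcal D)<+\infty$, then (RS′) is a safe approximation of (RS) with tightness factor $\theta(\mathcal D)$.*

*(ii) Unless* P = NP, *no test for (RS) has a constant tightness factor $\theta<\theta(\mathcal D)$.*

The best-known instance is interval uncertainty, where $A_0(x)\succeq\sum_iz_iA_i(x)$ must hold for all $\|z\|_\infty\le\rho$. Suppose that all $A_i(x)$, $i\in[I]$, have rank at most $\mu$. The matrix cube theorem states that (RS′) with $A_{i1}=-A_{i2}=A_i$ has tightness factor $\vartheta(\mu)$, where
$$\frac1{\vartheta(\mu)}=\min_{\|\lambda\|_1=1}\mathbb E\Big|\sum_{k\in[\mu]}\lambda_k\gamma_k^2\Big|$$
and the $\gamma_k$ are independent standard Gaussians. For even $\mu$ one has $\vartheta(\mu)=\sqrt\pi\,\Gamma(1+\mu/4)/\Gamma(1/2+\mu/4)$ (Helton et al. 2019). In particular, $\vartheta(2)=\pi/2$ and $\vartheta(4)=2$.

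**Corollary 6 (Optimality of the Matrix Cube Theorem).** *Let $\mu\ge2$. Unless* P = NP, *no test for interval uncertainty of rank at most $\mu$ has a constant tightness factor below $\vartheta(\mu)$.*

Both sides of (1) are quadratically homogeneous. A violating vector may therefore concentrate on a tiny part of the instance, and the usual soundness analysis of label cover does not cover such vectors. The next proposition controls them.

**Proposition 7 (Gap Problem for Subspaces).** *For every $\varepsilon>0$ there is a $k\in\mathbb N$ such that the following cases are NP-hard to distinguish, given a finite set $V$ and a basis of a subspace $\mathcal W\subseteq(\mathbb R^k)^V$.*

*(a) There is a $w\in\mathcal W$ such that every $w_v$ is a standard basis vector.*

*(b) Every $w\in\mathcal W$ satisfies $\sum_v\|w_v\|_\infty^2\le\varepsilon\sum_v\|w_v\|_2^2$.*

## 5 Application: Optimal Transport-Based Distributionally Robust Optimization

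Let $W\in\mathbb Q^{d\times L}$ have rank $d$, and consider the recourse cost $g(\xi)=\min\{\|y\|_1\mid Wy=\xi\}$. Let $\mathbb B_\rho(\hat{\mathbb P})$ be the type-1 Wasserstein ball of radius $\rho$ around a discrete distribution $\hat{\mathbb P}$ on $\mathbb R^d$, with Euclidean transportation cost. We study the constraint
$$\sup_{\mathbb P\in\mathbb B_\rho(\hat{\mathbb P})}\mathbb E_{\mathbb P}[g(\xi)]\le x.\tag{OT}$$
The function $g$ is a maximum of finitely many linear functions, so the exact reformulation of Zhen, Kuhn and Wiesemann (2021) applies. The number of pieces, however, can be exponential. The next result quantifies how much must be given up to avoid enumerating them.

**Corollary 8 (Two-Stage Problems over Wasserstein Balls).** *Constraint (OT) has a safe semidefinite approximation of polynomial size with tightness factor $\sqrt{\tau_L}$. Unless* P = NP, *no test has tightness factor $\sqrt{(2-\varepsilon)\ln L}$ for a fixed $\varepsilon\in(0,1)$ and all sufficiently large $L$. The lower bound holds for Wasserstein distances of every order, even if $\hat{\mathbb P}$ is a Dirac distribution.*

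**Remark 1 (Circumradius and Width).** Let $R$ be the circumradius of the polytope $\{z\mid|a_\ell^\top z|\le1\ \forall\ell\in[L]\}$. The point set $\{\pm a_\ell\}$ has width $2/R$. By Proposition 1 and Theorem 2, both quantities have approximation threshold $(1+o(1))\sqrt{2\ln L}$.

## Appendix A: Basic Concepts of Hardness of Approximation

A *label cover instance* consists of a bipartite multigraph $(U,V,E)$ without isolated vertices, an alphabet $\Sigma$, and maps $\pi_e:\Sigma\to\Sigma$ for $e\in E$. Edge $e$ has endpoints $u(e)\in U$ and $v(e)\in V$, and $E(v)$ denotes the set of edges at $v$. A labeling $\psi:U\cup V\to\Sigma$ satisfies $e$ if $\pi_e(\psi(u(e)))=\psi(v(e))$. The *size* of the instance is $n=\max\{|E|,|\Sigma|\}$.

**Theorem A.1 (Dinur and Steurer 2014, building on Moshkovitz and Raz 2010).** *For every $c>0$, it is NP-hard to distinguish label cover instances in which some labeling satisfies all edges from those in which no labeling satisfies more than a fraction $(\ln n)^{-c}$ of the edges.*

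A *constraint graph* consists of a vertex set $U$, a list $E$ of ordered pairs $e=(e_1,e_2)$ of vertices, and relations $\mathcal R_e\subseteq\Sigma^2$. The list is invariant under reversal, and all vertices have the same degree. A labeling $\psi:U\to\Sigma$ violates $e$ if $(\psi(e_1),\psi(e_2))\notin\mathcal R_e$.

**Theorem A.2 (PCP Theorem on Expanders; Dinur 2007).** *There are a fixed alphabet $\Sigma$ and constants $\eta,\lambda_0\in(0,1)$ with the following property. Among constraint graphs whose random walk has second largest eigenvalue at most $\lambda_0$, it is NP-hard to distinguish satisfiable ones from those in which every labeling violates at least a fraction $\eta$ of $E$.*

## Appendix B: Proofs

**Proof of Proposition 1.** Fix $x$ and put $C=\begin{pmatrix}0&p^\top\\p&M\end{pmatrix}$. Consider maximizing $\langle C,X\rangle$ over $X=\begin{pmatrix}1&z^\top\\z&Z\end{pmatrix}\succeq0$ subject to $\langle Q_\ell,Z\rangle\le\rho^2$ for all $\ell$. This problem has a Slater point. By conic duality, (RQ′) holds if and only if its optimal value is at most $r$. Rank-one matrices $X$ show that the approximation is safe.

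If (RQ′) fails, then some feasible $X$ has $\langle C,X\rangle>r$. Write $X=VV^\top$ with $V^\top CV$ diagonal, and set $(s,z)=V\xi$ for a uniform sign vector $\xi$. Then $z^\top Mz+2s\,p^\top z=\langle C,X\rangle>r$ for every $\xi$. The variable $s$ is a Rademacher sum of variance one, so $\mathbb P[|s|\le1]\ge1/3$ (Ben-Tal, Nemirovski and Roos 2002).

Moreover, $z^\top Q_\ell z=\rho^2\xi^\top R\xi$ for some $R\succeq0$ with trace at most one. For a standard Gaussian vector $\gamma$ and $\kappa\in(0,1/2)$,
$$\mathbb E\,e^{\kappa\xi^\top R\xi}=\mathbb E\,e^{\sqrt{2\kappa}\,\gamma^\top R^{1/2}\xi}\le\mathbb E\,e^{\kappa\gamma^\top R\gamma}\le(1-2\kappa)^{-1/2}.$$
Markov's inequality with $1-2\kappa=1/\tau_L$ gives $\mathbb P[z^\top Q_\ell z>\tau_L\rho^2]\le1/(4L)$. Hence some realization satisfies both $|s|\le1$ and $z\in\sqrt{\tau_L}\,\rho\mathcal Z$. One of $\pm z$ then violates (RQ) at level $\sqrt{\tau_L}\,\rho$. ∎

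**Proof of Theorem 2.** Take an instance from Proposition 3 for the parameter $\varepsilon/2$. Rescale each coordinate of $y$ by a rational number to obtain variables $z$ with $\varphi(y)\le\|z\|_2^2\le(1+\delta)\varphi(y)$. Here $\delta>0$ is a constant with $(1+\delta)(2-\varepsilon)\le(1-\delta)(2-\varepsilon/2)$. Let $\mathcal Z$ be the image of $\mathcal Y$, and set $\rho=1$ and $x=1-\delta$.

In case (a), $x$ is infeasible at level 1. In case (b), $x$ is feasible at level $\sqrt{(2-\varepsilon)\ln L}$. A test with this tightness factor would distinguish the two cases. ∎

**Proof of Proposition 3.** Fix $\delta\in(0,1/400]$ such that $1/\delta$ is an integer. Take a label cover instance from Theorem A.1 with $c=4$. We may assume that its size $n$ is large. Set
$$\tau=\delta^{-3},\qquad K=2\tau/\delta,\qquad B=K\lceil\log_2n\rceil,\qquad T=3^{\tau B},\qquad t=\ln T.$$
Then $t=\Theta(\ln n)$, $B\le\delta^3t$ and $BK\ge t/\delta$.

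*Step 1: Construction.* The variables are $y_{u,a}$ for $u\in U$ and $a\in\Sigma$, and
$$\varphi(y)=\frac1{|E|}\sum_{e\in E}\sum_{a\in\Sigma}y_{u(e),a}^2.$$
We use two explicit lists.

- The list $\mathcal G$ contains at most $4n$ vectors in $\{-1,1\}^\Sigma$. It is closed under negation, and the coordinates of a uniform element are uncorrelated. The truncated rows of a Sylvester–Hadamard matrix and their negatives form such a list.
- The list $\mathcal H$ contains at most $4n^2$ maps $H:\Sigma\to[B]\times[K]$. Two distinct labels collide under a uniform element with probability at most $1/(BK)$ (Carter and Wegman 1979).

The first group of inequalities is
$$\Big|\sum_{a\in\Sigma}g_ay_{u,a}\Big|\le1\qquad\forall u\in U,\ \forall g\in\mathcal G.\tag{2}$$
Averaging the squares over $g$ gives $\sum_ay_{u,a}^2\le1$. Hence $A$ has full column rank, and $\varphi\le1$ on $\mathcal Y$.

For $v\in V$, let $\Omega_v=(E(v)\times\mathcal G)^K$, and choose a prime $N=N_v$ between $|\Omega_v|$ and $2|\Omega_v|$. Then $\ln N\le5K\ln n\le5B$. Identify $\Omega_v$ with a subset of the field $\mathbb F_N$. Given $H\in\mathcal H$ and $(i,k)\in[B]\times[K]$, define the linear forms
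$$W_{ik}(e,g)=\sum_{a:\,H(\pi_e(a))=(i,k)}g_a\,y_{u(e),a},\qquad S_i(\omega)=\sum_{k\in[K]}W_{ik}(e_k,g_k)$$
for $\omega=(e_k,g_k)_{k\in[K]}\in\Omega_v$. Set $S_i(\omega)=0$ for $\omega\in\mathbb F_N\setminus\Omega_v$. The second group of inequalities is
$$\sum_{i\in[B]}|S_i(\alpha j_i+\beta)|\le1.\tag{3}$$
We impose (3) for all $v\in V$, $H\in\mathcal H$, $\alpha\in\mathbb F_N\setminus\{0\}$, $\beta\in\mathbb F_N$ and $(j_1,\dots,j_B)\in[N]^B$ with $\prod_ij_i\le T$. Each instance of (3) contributes $2^B$ rows to $A$, one for each choice of signs.

There are at most $e^{11B}$ choices of $(v,H,\alpha,\beta)$. The number of admissible tuples $(j_i)$ is at most
$$\sum_{j\in\mathbb N^B}\Big(T\Big/\prod_ij_i\Big)^{1+\delta}\le T^{1+\delta}(1+1/\delta)^B.$$
Consequently,
$$B\ln2\le\ln L\le(1+\delta)t+(13+1/\delta)B\le(1+2\delta)t.\tag{4}$$
Thus $L$ is polynomial in $n$ and tends to infinity with $n$. The tuples can be listed by depth-first search, so the construction takes polynomial time.

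*Step 2: Satisfiable instances.* Suppose that $\psi$ satisfies all edges. Let $y_{u,a}=1$ if $a=\psi(u)$, and $y_{u,a}=0$ otherwise. Then $\varphi(y)=1$, and the forms in (2) equal $\pm1$. For every $e\in E(v)$, the form $W_{ik}(e,g)$ equals $\pm1$ if $(i,k)=H(\psi(v))$ and vanishes otherwise. Hence at most one term in (3) is nonzero, and that term equals 1. This is case (a).

*Step 3: Unsatisfiable instances.* Suppose that no labeling satisfies more than a fraction $(\ln n)^{-4}$ of the edges, and let $y\in\mathcal Y$. Define
$$p_v(b)=\frac1{|E(v)|}\sum_{e\in E(v)}\ \sum_{a:\,\pi_e(a)=b}y_{u(e),a}^2,\qquad\sigma_v^2=\sum_bp_v(b)\le1,\qquad m_v=\max_bp_v(b).$$
If $v$ is the endpoint of a uniform edge, then $\mathbb E[\sigma_v^2]=\varphi(y)$.

Label each $v$ with a maximizer of $p_v$. Label each $u$ at random, choosing $a$ with probability at least $y_{u,a}^2$. In expectation, this satisfies at least a fraction $\mathbb E[m_v]$ of the edges. Hence $\mathbb E[m_v]\le(\ln n)^{-4}$.

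Steps 4 and 5 prove the implication
$$m_v\le\frac\delta{t^2}\quad\Longrightarrow\quad\sigma_v^2\le\sigma^2:=\frac1{2(1-161\delta)\,t}.\tag{5}$$
Given (5), Markov's inequality yields
$$\varphi(y)\le\sigma^2+\frac{t^2}{\delta(\ln n)^4}=(1+o(1))\,\sigma^2.$$
By (4), this is case (b) if $\delta$ is small enough in terms of $\varepsilon$ and $n$ is large.

*Step 4: A Gaussian lower bound.* Suppose that (5) fails at $v$. After scaling $y$ down, we have $y\in\mathcal Y$, $m_v\le\delta/t^2$ and $\sigma_v^2=\sigma^2\le1/t$.

Let $q_{ik}=\sum_{b:H(b)=(i,k)}p_v(b)$, so that $\sum_{i,k}q_{ik}=\sigma^2$. Averaging over $\mathcal H$ shows that some $H$ satisfies
$$\sum_{i,k}q_{ik}^2\le\frac{\sigma^4}{BK}+\sigma^2m_v\le\frac{2\delta}{t^3}.$$
Fix this $H$. If $\omega$ is uniform on $\Omega_v$, then the $K$ summands of $S_i(\omega)$ are independent and symmetric with variances $q_{ik}$.

For $\lambda\ge0$, let $\bar f_i(\lambda)$ be the average of $\exp(\lambda|S_i(\omega)|)$ over $\omega\in\mathbb F_N$. Since $|\Omega_v|\ge N/2$,
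$$\bar f_i(\lambda)\ge\frac12\prod_k\mathbb E\cosh(\lambda W_{ik})\ge\frac12\prod_k\Big(1+\frac{\lambda^2q_{ik}}2\Big).$$
For $\lambda\le5t$, the inequality $\ln(1+s)\ge s-s^2/2$ gives
$$\sum_i\ln\bar f_i(\lambda)\ge\frac{\lambda^2\sigma^2}2-\frac{\lambda^4}8\cdot\frac{2\delta}{t^3}-B\ge\frac{\lambda^2\sigma^2}2-157\delta t-B.$$
Next, define
$$\Phi(\lambda)=\sum_{i\in[B]}\max_{j\in[N]}\big\{\lambda|S_i(\alpha j+\beta)|-\ln j\big\}.$$
Let $(\alpha,\beta)$ be uniform. By Lemma C.1, the nonnegative shortfall of the $i$-th maximum below $\ln\bar f_i(\lambda)$ has expectation at most 1. Sum these shortfalls over all $i$ and over the $5/\delta$ values $\lambda=\delta t,2\delta t,\dots,5t$. For some $(\alpha,\beta)$, the total is at most $5B/\delta$. Fix this pair. As $B+5B/\delta\le\delta t$ and $\Phi(0)=0$, we obtain
$$\Phi(\lambda)\ge\frac{\lambda^2\sigma^2}2-158\delta t\qquad\forall\lambda\in\{0,\delta t,2\delta t,\dots,5t\}.\tag{6}$$

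*Step 5: Contradiction.* By (3), Lemma C.2 applies to the numbers $s_{ij}=|S_i(\alpha j+\beta)|$. Inequality (6) and $\sigma^2\ge1/(2t)$ give $\Phi(5t)\ge(6.25-158\delta)t>5t$. The lemma therefore provides a $\lambda^\star\in[0,5t]$ with
$$\Phi(\lambda^\star)\le\lambda^\star-t+\ln N\le\lambda^\star-t+\delta t.$$
Let $\lambda$ be the largest multiple of $\delta t$ not exceeding $\lambda^\star$. Since $\Phi$ is nondecreasing, (6) implies $\lambda^2\sigma^2/2-158\delta t\le\lambda-t+2\delta t$. Hence
$$(1-160\delta)\,t\le\lambda-\frac{\lambda^2\sigma^2}2\le\frac1{2\sigma^2}=(1-161\delta)\,t,$$
which is false. This proves (5). ∎

**Proof of Theorem 4.** *Lower bounds.* Take an instance from Proposition 3 for the parameter $\varepsilon/2$, and put $\kappa=1/((2-\varepsilon/2)\ln L)$. For $s\in\mathbb R^L$, write $s=Ay+s^\perp$ with $s^\perp$ orthogonal to the range of $A$. Then $q(s)=\varphi(y)-\|s^\perp\|_2^2$ is a rational quadratic form in $s$. The idea of penalizing the distance to a subspace also appears in Arora et al. (2005).

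In case (a), $q(s)=1$ for some $s\in\{-1,0,1\}^L$. In case (b), every $s\in[-1,1]^L$ satisfies $\|Ay\|_\infty\le1+\|s^\perp\|_2$, so
$$q(s)\le\kappa(1+\|s^\perp\|_2)^2-\|s^\perp\|_2^2\le\frac\kappa{1-\kappa}.$$
The gap is at least $1/\kappa-1$. This proves the lower bound in (i), with $d=L$.

For (ii), note that the diagonal entries of $q$ lie in $[-1,1]$. Indeed, if $s$ is a standard basis vector, then $\|Ay\|_2\le1$ and $\|s^\perp\|_2\le1$. Replace each $s_\ell$ with the average of $k=2L\lceil\ln L\rceil^2$ variables in $\{-1,1\}$, and delete the diagonal of the resulting form. The averages can take the values $-1$, $0$ and $1$. The deletion shifts all objective values by a constant of modulus at most $L/k=o(1/\ln L)$. The gap is thus at least $(2-\varepsilon/2-o(1))\ln L$. The number of variables $d=Lk$ satisfies $\ln d=(2+o(1))\ln L$, which proves the lower bound in (ii).

*Upper bounds.* Assertion (i) follows from Proposition 1. For (ii), let $X$ attain
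$$S=\max\{\langle M,X\rangle\mid X\succeq0,\ X_{ii}\le1\ \forall i\}\ge0.$$
System (RQ′) holds if and only if $\rho^2S\le r$. It thus suffices to find a point of the box with value at least $S/((1+o(1))\ln d)$. We repeatedly use that
$$\langle M,Y\rangle\le S\max_iY_{ii}\qquad\forall Y\succeq0.\tag{7}$$

Let $\eta=1/\ln d$, $a^2=\ln d+4\ln\ln d$ and $\nu=e^{-a^2/2}$, so that $d\nu^2=\eta^4$. Draw $\gamma\sim\mathcal N(0,X)$, let $z$ be its projection onto $[-a,a]^d$, and set $u=\gamma-z$. Gaussian tail bounds give $\mathbb P[u_i\ne0]\le\nu$ and $\mathbb E[u_i^2]\le\nu$.

Let $\chi$ be the indicator of the event that $u$ has at most $k=d\nu/\eta^2$ nonzero entries. Then $\mathbb E[1-\chi]\le\eta^2$. With $w=\sqrt\eta\,\gamma+u/\sqrt\eta$, we have the identity
$$z^\top Mz=(1+\eta)\,\gamma^\top M\gamma+(1+1/\eta)\,u^\top Mu-w^\top Mw.$$
We bound the three terms on the event $\chi=1$.

- The Cauchy–Schwarz inequality gives $\mathbb E[(1-\chi)\gamma_i^2]\le2\eta$. By (7), $\mathbb E[\chi\gamma^\top M\gamma]\ge(1-2\eta)S$.
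- If $\chi=1$, then $k\operatorname{Diag}(u_i^2)-uu^\top\succeq0$. As $M$ has zero diagonal, (7) gives $\mathbb E[\chi u^\top Mu]\ge-k\nu S=-\eta^2S$.
- We have $\mathbb E[w_i^2]\le2\eta+2\nu/\eta\le4\eta$. By (7), $\mathbb E[\chi w^\top Mw]\le4\eta S$.

Hence $\mathbb E[\chi z^\top Mz]\ge(1-9\eta)S$. Since $\chi z/a\in[-1,1]^d$, the maximum over the box is at least $(1-9\eta)S/a^2$. It is attained at a vertex because $M$ has zero diagonal. ∎

**Proof of Theorem 5.** Safety of (RS′) is immediate. For (i), suppose that (RS′) fails. Consider the set of matrices $Y_0+\rho\sum_iY_i$ with $Y_0,Y_i\succeq0$ and $Y_i\succeq A_{ij}$. It is convex, and it is closed because all summands are positive semidefinite. Separating $A_0$ from it gives an $X\succeq0$ with
$$\langle A_0,X\rangle<\rho\sum_i\inf\{\langle X,Y\rangle\mid Y\succeq0,\ Y\succeq A_{ij}\ \forall j\}.$$
By conic duality, the $i$-th infimum equals $\sum_j\langle A_{ij},X_j\rangle$ for some $X_j\succeq0$ with $\sum_jX_j\preceq X$.

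Decompose the $X_j$ and $X-\sum_jX_j$ into rank-one matrices $w_1w_1^\top,\dots,w_mw_m^\top$. Let $\xi$ be uniform on the vectors $\pm\sqrt m\,w_1,\dots,\pm\sqrt m\,w_m$, so that $\xi$ has covariance $X$. The $i$-th infimum is then at most $\mathbb E[h(R_i\xi)]\le\theta(\mathcal D)\,\mathbb E[h(R_i\gamma)]$, where $\gamma\sim\mathcal N(0,X)$. Thus
$$\mathbb E[\gamma^\top A_0\gamma]<\rho\,\theta(\mathcal D)\sum_i\mathbb E[h(R_i\gamma)],$$
and (1) fails at level $\theta(\mathcal D)\rho$.

For (ii), fix $\theta<\theta(\mathcal D)$. By continuity, there is a $\xi$, uniform on a finite symmetric list $\Xi$ of rational vectors, such that $h_1=\mathbb E[h(\xi)]$ and $h_0=\mathbb E[h(\gamma_\xi)]$ satisfy $h_1>\theta(h_0+2\delta)$ for some $\delta>0$.

For $a\in\mathbb R^k$, define $F(a)=\mathbb E[h(\sum_ja_j\xi_j)]$, where the $\xi_j$ are independent copies of $\xi$. Then $F(a)\le C\|a\|_2^2$ for a constant $C$ independent of $k$. By Lemma C.3, there is an $\varepsilon'>0$ independent of $k$ such that
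$$\|a\|_\infty^2\le\varepsilon'\|a\|_2^2\quad\Longrightarrow\quad F(a)\le(h_0+\delta)\|a\|_2^2.$$

Apply Proposition 7 with $\varepsilon=\varepsilon'\delta/C$, and express $w\in\mathcal W$ in the given basis. Introduce one block for each $v\in V$ and each $(\xi_1,\dots,\xi_k)\in\Xi^k$, with $R_iw=\sum_jw_{v,j}\xi_j$. Let $A_0(x)$ represent the form $x|\Xi|^k\sum_v\|w_v\|_2^2$. The instance has polynomial size and satisfies (P), and (1) becomes
$$x\sum_v\|w_v\|_2^2\ge\rho\sum_vF(w_v)\qquad\forall w\in\mathcal W.$$

Choose $\rho=1$ and a rational $x$ with $\theta(h_0+2\delta)\le x<h_1$. In case (a), the distinguished vector has $F(w_v)=h_1$ for all $v$, so $x$ is infeasible at level 1.

In case (b), the vertices with $\|w_v\|_\infty^2>\varepsilon'\|w_v\|_2^2$ carry at most a fraction $\varepsilon/\varepsilon'=\delta/C$ of $\sum_v\|w_v\|_2^2$. Hence $\sum_vF(w_v)\le(h_0+2\delta)\sum_v\|w_v\|_2^2$, and $x$ is feasible at level $\theta$. A test with tightness factor $\theta$ would distinguish the two cases. ∎

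**Proof of Corollary 6.** Let $\lambda\in\mathbb Q^\mu$ be nonzero, and let $\mathcal D=(\operatorname{Diag}\lambda,-\operatorname{Diag}\lambda)$. Then (RS) is an instance of interval uncertainty of rank at most $\mu$, and $h(w)=|\sum_k\lambda_kw_k^2|$. Taking $\xi$ uniform on the signed standard basis vectors gives
$$\theta(\mathcal D)\ge\|\lambda\|_1\Big/\,\mathbb E\Big|\sum_k\lambda_k\gamma_k^2\Big|.$$
The right-hand side can be made arbitrarily close to $\vartheta(\mu)$, and Theorem 5 (ii) applies. ∎

**Proof of Proposition 7.** Take a constraint graph from Theorem A.2. We consider real functions $f$ on the pairs $(e,a)$ with $a\in\mathcal R_e$, equipped with the norm $\|f\|^2=\mathbb E_e\sum_af(e,a)^2$.

An *incidence* of a vertex $u$ is a pair $(e,s)\in E\times\{1,2\}$ with $e_s=u$. Define
$$(Df)(e)=\sum_af(e,a),\qquad(Pf)(u,b)=\mathbb E_{(e,s):\,e_s=u}\sum_{a:\,a_s=b}f(e,a).$$
All norms below average over edges or vertices and sum over labels.

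*Step 1: A contraction.* We show that there is a constant $\kappa<1$ such that, for unsatisfiable instances,
$$\|Pf\|^2\le\kappa\|Df\|^2\qquad\forall f\ge0.\tag{8}$$
Let $F=Df$, normalized so that $\|F\|=1$, and let $\varsigma$ be its standard deviation. Let $\bar F(u)=\sum_b(Pf)(u,b)$, which is the average of $F$ over the incidences of $u$.

The adjoint of this averaging operator maps $\phi$ to $e\mapsto(\phi(e_1)+\phi(e_2))/2$. On functions with mean zero, its squared norm is at most $(1+\lambda_0)/2$. Therefore
$$\|Pf\|^2\le\|\bar F\|^2\le1-(1-\lambda_0)\varsigma^2/2.$$

Next, let $\psi(u)$ maximize $(Pf)(u,\cdot)$, and let $\Psi(u)$ be the maximum. As $0\le\Psi\le\bar F$, we have $\|Pf\|^2\le\mathbb E[\bar F\Psi]\le\mathbb E[\Psi]+\varsigma$. If $\psi$ violates $e$, then every $a\in\mathcal R_e$ disagrees with $\psi$ at one endpoint at least. Hence
$$\mathbb E[\Psi]\le\mathbb E_e\big[F(e)\big(1-\tfrac12\mathbf 1\{\psi\text{ violates }e\}\big)\big]\le1-\eta/2+\varsigma/2.$$
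The first bound on $\|Pf\|^2$ proves (8) if $\varsigma\ge\eta/6$, and the second one proves it otherwise.

*Step 2: The subspace.* Let $G=P^*P$, and define the symmetric operator $Q$ through
$$\langle f,Qf\rangle=\mathbb E_{e,s}\sum_b\Big(\sum_{a:\,a_s=b}f(e,a)\Big)^2.$$
Then $0\preceq G\preceq Q\preceq|\Sigma|\,\mathrm{Id}$. We can write $Q=\mathrm{Id}+C$, where $C$ couples only distinct labels of the same edge and has entries in $[0,1]$.

Let $\mathcal W_0=\ker(Q-G)$. This is the space of all $f$ for which $\sum_{a:a_s=b}f(e,a)$ depends only on $(e_s,b)$. For a constant $m$ to be chosen below, set $V=E^m$ and $\mathcal W=\mathcal W_0^{\otimes m}$. Padding with zeros embeds $\mathcal W$ in $(\mathbb R^k)^V$ with $k=|\Sigma|^{2m}$. A basis can be computed in polynomial time.

If the instance is satisfiable, then the indicator of a satisfying labeling lies in $\mathcal W_0$. Its tensor power establishes case (a).

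*Step 3: Unsatisfiable instances.* Let $0<c\le\min\{1/2,1/|\Sigma|\}$, and define
$$\mathcal M=\mathrm{Id}-c(Q-G)=(1-c)\,\mathrm{Id}+cG-cC.$$
This operator is positive semidefinite and acts as the identity on $\mathcal W_0$. Hence the orthogonal projection $\Pi$ onto $\mathcal W$ satisfies $\Pi\preceq\mathcal M^{\otimes m}$.

Consider an $f$ that is supported on a single label $a(v)$ for each $v\in V$, and put $F(v)=|f(v,a(v))|$. Expanding the tensor power gives
$$\langle f,\mathcal M^{\otimes m}f\rangle=\sum_{\mathcal I\subseteq[m]}c^{|\mathcal I|}(1-c)^{m-|\mathcal I|}\sum_{\mathcal J\subseteq[m]\setminus\mathcal I}\Big(\frac{-c}{1-c}\Big)^{|\mathcal J|}\langle f,G^{\mathcal I}C^{\mathcal J}f\rangle,$$
where the superscripts indicate the tensor factors on which an operator acts. Fix $\mathcal I$.

For $\mathcal J=\emptyset$, we apply (8) to one factor at a time, keeping all other arguments fixed. This is legitimate because $P$ and $D$ preserve nonnegativity. We obtain
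$$\langle f,G^{\mathcal I}f\rangle\le\big\|P^{\mathcal I}|f|\big\|^2\le\kappa^{|\mathcal I|}\big\|D^{\mathcal I}|f|\big\|^2=\kappa^{|\mathcal I|}\|f\|^2.$$
The equality holds because $f$ has only one label for each $v$.

For $\mathcal J\ne\emptyset$, draw a pair $(v,v')$ as follows. Outside $\mathcal I$, their coordinates are equal and uniform. In each coordinate of $\mathcal I$, they are the edges of two independent incidences of a uniform vertex. Both $v$ and $v'$ are then uniform on $V$.

Let $\mathcal J(v,v')$ be the set of coordinates outside $\mathcal I$ in which $a(v)$ and $a(v')$ differ. Since $C$ has zero diagonal and entries in $[0,1]$,
$$|\langle f,G^{\mathcal I}C^{\mathcal J}f\rangle|\le\mathbb E\big[F(v)F(v')\,\mathbf 1\{\mathcal J(v,v')=\mathcal J\}\big].$$
These events are disjoint for different $\mathcal J$. The inner sum over $\mathcal J\ne\emptyset$ is therefore at most $2c\,\mathbb E[F(v)F(v')]\le2c\|f\|^2$. Altogether,
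$$\|\Pi f\|^2\le\big[(1-c+c\kappa)^m+2c\big]\,\|f\|^2\le\varepsilon\|f\|^2$$
if we first choose $c\le\varepsilon/4$ and then choose $m$ large.

Finally, let $w\in\mathcal W$, and let $f$ retain one entry of largest modulus from each $w_v$. Then $\|f\|^2=\langle w,f\rangle=\langle w,\Pi f\rangle\le\sqrt\varepsilon\,\|w\|\,\|f\|$. This is case (b). ∎

**Proof of Corollary 8.** By linear programming duality, $g$ is the support function of $\mathcal Z=\{z\mid\|W^\top z\|_\infty\le1\}$. Its Lipschitz modulus is $R=\max_{z\in\mathcal Z}\|z\|_2$. The worst-case expectation in (OT) equals $\mathbb E_{\hat{\mathbb P}}[g]+\rho R$ (Mohajerin Esfahani and Kuhn 2018). Indeed, the Lipschitz property gives the upper bound. It is approached by moving a vanishing mass in the direction of a point of $\mathcal Z$ of maximal norm.

Let $S$ be the optimal value of the lifted problem in the proof of Proposition 1 for $M=\mathrm{Id}$, $p=0$ and $\rho=1$. Then $R^2\le S\le\tau_LR^2$, and $\mathbb E_{\hat{\mathbb P}}[g]+\rho\sqrt S\le x$ is the desired safe approximation.

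If $\hat{\mathbb P}$ is the Dirac distribution at the origin, then the worst-case expectation equals $\rho R$ for Wasserstein distances of every order. The lower bound now follows from Theorem 2. ∎

## Appendix C: Auxiliary Results

**Lemma C.1 (Weighted Maxima).** *Let $N$ be prime, and let $f:\mathbb F_N\to(0,\infty)$ have average $\bar f$. Let $\alpha\in\mathbb F_N\setminus\{0\}$ and $\beta\in\mathbb F_N$ be independent and uniform. Then $f^\star=\max_{j\in[N]}f(\alpha j+\beta)/j$ satisfies $\mathbb E[\ln^+(\bar f/f^\star)]\le1$.*

*Proof.* It suffices to show that $\mathbb P[f^\star<x]\le x/\bar f$ for all $x>0$, since the expectation is then at most $\int_0^\infty e^{-s}\,ds$.

The map $j\mapsto\alpha j+\beta$ is a bijection from $[N]$ to $\mathbb F_N$. If $\max f\ge xN$, then $f^\star\ge x$ with certainty. Otherwise, let $\mathcal A_j=\{\omega\mid f(\omega)\ge xj\}$, and let $Y$ count the indices $j$ with $\alpha j+\beta\in\mathcal A_j$. Then $\mathbb E[Y]$ is the average of $\lfloor f/x\rfloor$, which is at least $\bar f/x-1$.

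For $j<j'$, the pair $(\alpha j+\beta,\alpha j'+\beta)$ is uniform over all pairs of distinct elements, and $\mathcal A_{j'}\subseteq\mathcal A_j$. Both indices are therefore counted with probability
$$\frac{|\mathcal A_{j'}|(|\mathcal A_j|-1)}{N(N-1)}\le\frac{|\mathcal A_{j'}|\,|\mathcal A_j|}{N^2}.$$
Thus $\mathbb E[Y^2]\le\mathbb E[Y]+\mathbb E[Y]^2$. The second moment inequality gives $\mathbb P[Y=0]\le1/(1+\mathbb E[Y])\le x/\bar f$. ∎

**Lemma C.2 (Lagrangian Bound).** *Let $t,\Lambda>0$, and let $s_{ij}\ge0$ for $i\in[B]$ and $j\in[N]$. Suppose that $\sum_is_{ij_i}\le1$ whenever $\sum_i\ln j_i\le t$. Define $\Phi(\lambda)=\sum_i\max_j\{\lambda s_{ij}-\ln j\}$. If $\Phi(\Lambda)>\Lambda$, then $\Phi(\lambda^\star)\le\lambda^\star-t+\ln N$ for some $\lambda^\star\in[0,\Lambda]$.*

*Proof.* Call $\sum_i\ln j_i$ the cost of the tuple $(j_i)$. Call a tuple optimal for $\lambda$ if it attains all maxima in $\Phi(\lambda)$.

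The values $\lambda\in[0,\Lambda]$ that have an optimal tuple of cost at most $t$ form a closed set. This set contains $0$, and it does not contain $\Lambda$ because $\Phi(\Lambda)>\Lambda$. Let $\lambda^\star$ be its largest element. There are only finitely many tuples, so letting $\lambda\downarrow\lambda^\star$ shows that some tuple of cost greater than $t$ is also optimal for $\lambda^\star$.

Transform the cheaper of these two tuples into the other, one coordinate at a time. All intermediate tuples are optimal for $\lambda^\star$, and each step changes the cost by at most $\ln N$. Hence one of them has cost in $[t-\ln N,t]$. Evaluating $\Phi(\lambda^\star)$ at this tuple proves the claim. ∎

**Lemma C.3 (Central Limit Estimate).** *Let $\xi_1,\xi_2,\dots$ be independent copies of a bounded symmetric random vector $\xi$. Let $h$ be continuous with $0\le h(w)\le C\|w\|_2^2$. For every $\delta>0$ there is an $\varepsilon'>0$ such that*
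$$\mathbb E\Big[h\Big(\sum_ja_j\xi_j\Big)\Big]\le\mathbb E[h(\gamma_\xi)]+\delta$$
*for all $k\in\mathbb N$ and all $a\in\mathbb R^k$ with $\|a\|_2=1$ and $\|a\|_\infty^2\le\varepsilon'$.*

*Proof.* Otherwise the inequality fails along a sequence of unit vectors with $\|a\|_\infty\to0$. By the Lindeberg–Feller theorem, the corresponding sums converge in distribution to $\gamma_\xi$. Their fourth moments are uniformly bounded, so the values of $h$ are uniformly integrable. The expectations therefore converge to $\mathbb E[h(\gamma_\xi)]$, a contradiction. ∎
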